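\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\title{A gap theorem for stable sheaves on Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{note*}{Notation}
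\newtheorem{stepa}{Step}
\newtheorem{stepb}{Step}

\begin{document}

\begin{abstract}
Let $X$ be a simply connected projective $n$-fold with trivial canonical bundle on which every non-trivial pseudo-effective line bundle is big, for example one of Picard number one. We prove that every $L$-stable reflexive sheaf of rank $r\geq 2$ on $X$ satisfies $\Delta\cdot L^{n-2}\geq c\,(L^{n})^{1-2/n}$, where $c>0$ depends only on $n$ and $r$. In particular, for $n\geq 3$ the second Chern class bounds the volume of a polarization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are complex.

Many uniform results on lc-trivial fibrations assume that the general fiber has a polarization of bounded volume. This is the case for Birkar's effective canonical bundle formula \cite[Lemma 7.4]{birkar-nefpart} and for Hashizume's theorems on Cartier indices and base point freeness \cite{hashizume}. The assumption has recently been removed from the bound on the denominators of the moduli part (see \cite{hls} and the work of OpenAI cited there), and the moduli part is now known to be b-semi-ample \cite{bfmt}. The underlying question, namely what bounds the volume of a polarization on a Calabi--Yau variety, is still open. When the variety has a fibration, one can try induction with the canonical bundle formula. We study manifolds on which such an induction cannot start.

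We call a smooth projective variety $X$ of dimension $n\geq 2$ a {\em primitive Calabi--Yau manifold} if it is simply connected, $K_{X}\sim 0$, and every pseudo-effective line bundle on $X$ is trivial or big. The last condition excludes fibrations and divisorial contractions on all minimal models of $X$, and it is automatic if the Picard number is one. Hyperk\"ahler manifolds are allowed. For a sheaf $\cE$ of rank $r$ we put $\Delta(\cE)=2rc_{2}(\cE)-(r-1)c_{1}(\cE)^{2}$. Bogomolov's inequality says that $\Delta(\cE)\cdot L^{n-2}\geq 0$ if $\cE$ is slope stable with respect to an ample divisor $L$. We show that it has a uniform gap.

\begin{thm}[Main result]\label{thm--main}
For all integers $n,r\geq 2$ there is $c>0$, depending only on $n$ and $r$, with the following property. Suppose that
\begin{itemize}
\item $X$ is a primitive Calabi--Yau manifold of dimension $n$,
\item $L$ is an ample $\Q$-divisor on $X$, and
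\item $\cE$ is a reflexive sheaf of rank $r$ on $X$ that is slope stable with respect to $L$.
\end{itemize}
Then
$$\Delta(\cE)\cdot L^{n-2}\geq c\,(L^{n})^{1-\frac{2}{n}}.$$
\end{thm}

The order of growth is optimal, as the tangent bundles of hyperk\"ahler manifolds of Picard number one and large degree show. Some hypothesis on $X$ is needed: on a product of two K3 surfaces, the inequality fails for the pullback of a stable bundle on one factor when the other factor is made small. For a vector bundle, the theorem says that on a Ricci-flat $X$ of volume one, with K\"ahler class proportional to $L$, the trace-free curvature of the Hermitian--Yang--Mills connection has $L^{2}$-norm bounded below in terms of $n$ and $r$. No bound on the diameter or on the injectivity radius is assumed.

Strengthenings of Bogomolov's inequality on Calabi--Yau threefolds, of a different shape, were proposed by Douglas--Reinbacher--Yau \cite{dry}. For the tangent bundle, the known inequalities bound $c_{2}(X)\cdot L^{n-2}$ from above in terms of the degree (see, for example, \cite{kw}). Theorem \ref{thm--main} goes in the other direction, which is the one needed for boundedness.

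\begin{cor}\label{cor--bounded}
For every $n\geq 3$ there is $C>0$ such that every ample divisor $L$ on a primitive Calabi--Yau $n$-fold $X$ satisfies
$$L^{n}\leq C\bigl(c_{2}(X)\cdot L^{n-2}\bigr)^{\frac{n}{n-2}}.$$
For fixed $r\geq 2$ and $w$, the pairs $(X,L)$ that carry a stable reflexive sheaf of rank $r$ with $\Delta\cdot L^{n-2}\leq w$ form a bounded family. In particular, the pairs with $c_{2}(X)\cdot L^{n-2}\leq w$ form a bounded family.
\end{cor}

Thus, for fibers of this kind, a bound on the volume of the polarization can be replaced by a bound on a second Chern number. Likewise, simply connected Calabi--Yau threefolds of Picard number one whose first Pontryagin class has bounded divisibility fall into finitely many deformation types.

The proof uses the following analogue for line bundles.

\begin{thm}\label{thm--line}
For every $n\geq 2$ there is $c>0$ with the following property. Let $X$ be a primitive Calabi--Yau $n$-fold, $L$ an ample $\Q$-divisor, and $M$ a non-trivial line bundle such that $L+M$ and $L-M$ are pseudo-effective. Then $L^{n}\geq c$.
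\end{thm}

If $M$ is big, this is Birkar's volume bound \cite[Corollary 1.4]{birkar-pol}. The point is that neither $M$ nor $-M$ is assumed to be pseudo-effective.

We do not prove that Calabi--Yau manifolds are bounded, nor the effective b-semi-ampleness conjecture. Our constants come from an argument by contradiction and are not explicit.

Here is the idea. If $\Delta(\cE)$ is very small, then a flag bundle $E$ attached to $\cE$ carries a line bundle $\xi$ such that $\ell\xi+L$ is big for a very large $\ell$. The $\Gm$-torsor $Y$ of $\xi\boxtimes\xi^{-1}$ over $E\times E$ is then much larger than $E$, but it contains a copy of $E$ over the diagonal. A Wronskian turns this discrepancy into a foliation on $Y$. We show that the foliation gives a holomorphic connection, which cannot exist.

The use of a $\mathbb{P}^{1}$-bundle over the square of a variety comes from the recent proofs of non-vanishing, due to OpenAI and to \cite{abundance}. The passage from small Seshadri constants to fibrations follows \cite{ekl}, \cite{nakamaye}, \cite{ambro-ito} and \cite[Lemma 3.2]{hls}. Xu \cite{xu} used jets along the diagonal and positivity outside codimension two to bound Picard numbers, and Lemma \ref{lem--tangent} is in the same spirit. The part of the argument that concerns $\xi$ can be seen as a uniform version of the theorem of H\"oring--Peternell \cite{hp} that the tangent sheaf of such a variety is not pseudo-effective.

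\section{Definitions}

This section fixes the notation and lists the results that we quote.

\begin{note*}
We argue with sequences of counterexamples, omit the index, and pass to subsequences freely. We write $x\lesssim y$ if $x\leq Cy$ with $C$ independent of the member of the sequence. Limits and $o(\cdot)$ refer to the sequence. The integer $m$ is taken sufficiently large and divisible {\em after} a member has been fixed, and $o_{m}(\cdot)$, $O_{m}(\cdot)$ refer to $m\to\infty$.

Both theorems allow us to rescale $L$, so we assume $1\leq L^{n}\leq 2$. We put $\deg D=D\cdot L^{n-1}$. Tensor operations on reflexive sheaves are followed by the double dual.
\end{note*}

\begin{defn}[Volume and width]
Let $Y$ be a smooth quasi-projective variety of dimension $d$ and $\cL$ a $\Q$-line bundle on it. We say that $\cL$ is {\em of finite type} if the spaces $H^{0}(Y,m\cL)$ form a graded linear series of a divisor on a projective birational model of $Y$. We put $\vol(\cL)=\limsup d!\,h^{0}(m\cL)/m^{d}$. The {\em width} $\gamma(\cL)$ is the supremum of $\frac{1}{m}\mathrm{ord}_{y}(s)$ over all $m$ and all $0\neq s\in H^{0}(m\cL)$, where $y$ is a very general point. Counting conditions gives $\gamma(\cL)\geq\vol(\cL)^{1/d}$.
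\end{defn}

\begin{defn}[Successive minima, {\cite{ambro-ito}}]
Let $A$ be a big and semi-ample $\Q$-divisor on a projective variety of dimension $d$, and let $x$ be a very general point. Let $B_{x}(t)$ be the common zero locus of all sections of all $mA$ that have order $>mt$ at $x$. We put $\epsilon_{i}(A)=\inf\{t\mid \mathrm{codim}_{x}B_{x}(t)<i\}$. Then $\gamma(A)=\epsilon_{1}\geq\dots\geq\epsilon_{d}>0$, and $\epsilon_{d}$ is the Seshadri constant at $x$.
\end{defn}

We use the following results. In (F2)--(F5), $X$ is a primitive Calabi--Yau manifold.

\begin{itemize}
\item[(F1)] We have $\prod\epsilon_{i}\leq\vol(A)\leq d!\prod\epsilon_{i}$. If $F$ is a component of $B_{x}(t)$ through $x$, then a section of $mA$ of order $w$ at $x$ has order at least $w-mt$ along $F$ (\cite{ambro-ito}, \cite{nakamaye}).

\item[(F2)] Since $X$ is not a product, its holonomy group is $\mathrm{SU}(n)$ or $\mathrm{Sp}(n/2)$, and $T_{X}$ is stable \cite{beauville}. If $\Omega_{X}^{\otimes i}\otimes T_{X}^{\otimes j}\otimes\cO(D)$ has a non-zero section, then $D$ is pseudo-effective \cite{cp}.

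\item[(F3)] A stable reflexive sheaf of rank at least two on $X$ has $\Delta\cdot L^{n-2}>0$. Indeed, equality would make it projectively flat \cite{bando-siu}, and $X$ is simply connected. Restricting to a general surface, we see that such a sheaf has no holomorphic connection outside a subset of codimension three.

\item[(F4)] Tensor products of semistable sheaves are semistable, also with respect to a movable curve class \cite{gkp}. A polystable reflexive sheaf of degree zero, with locally free locus $X^{0}$, has a reductive {\em holonomy group} $\widetilde{G}$ and comes from a principal $\widetilde{G}$-bundle $\cP$ on $X^{0}$. For every representation $W$, the associated reflexive sheaf $\cP(W)$ is polystable of degree zero and $H^{0}(\cP(W))=W^{\widetilde{G}}$. The group $\widetilde{G}$ is connected, because $X^{0}$ is simply connected \cite{balaji-kollar}.

\item[(F5)] If $\mathcal{S}$ is a subsheaf of rank $\rho$ of a semistable sheaf of degree zero, and $m\geq 0$, then
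$$h^{0}(\mathcal{S}(mL))\leq\rho\,\frac{L^{n}}{n!}\bigl(m+O(\log(\rho+1))\bigr)^{n},$$
with an implied constant depending only on $(X,L)$ \cite[Theorem 3.3]{langer}. This holds on any smooth polarized variety. Below, $\rho$ grows polynomially in $m$, so the logarithm is negligible.
\end{itemize}

\begin{lem}\label{lem--primitive}
Let $X$ be a primitive Calabi--Yau $n$-fold.
\begin{enumerate}
\item There is $a>0$, depending only on $n$, such that every non-trivial pseudo-effective line bundle has degree at least $a$.
\item The ample model of a big $\Q$-divisor $D$ is isomorphic to $X$ in codimension one. In particular, the stable base locus of $D$ has codimension at least two. Moreover, $tL-D$ is big for $t>n\deg D$.
\end{enumerate}
\end{lem}

\begin{proof}
For big $D$, the Khovanskii--Teissier inequality gives $\deg D\geq\vol(D)^{1/n}$. If $D$ is integral, then $\vol(D)$ is bounded below by \cite[Corollary 1.4]{birkar-pol}. This proves (1).

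The ample model exists by \cite{bchm}. It contracts no divisor, since a contracted divisor is not big. Hence we can choose $b$ and $m/b$ general members of $|bD|$ without common components. Vanishing on all of them imposes at most $m^{n}t^{n-1}\deg D/(n-1)!+o_{m}(m^{n})$ conditions on $H^{0}(mtL)$. This gives the last assertion.
\end{proof}

\section{Foliations from linear systems}

In this section we prove two general lemmas and deduce Theorem \ref{thm--line}.

\begin{lem}\label{lem--gap}
Consider a sequence of smooth quasi-projective varieties $Y$ of dimension $d$, with $\Q$-line bundles $\cL$ of finite type and positive volume. Put $\gamma=\gamma(\cL)$. Let $\deg\colon\Pic(Y)\to\mathbb{R}$ be a homomorphism and $\eta\geq 0$ a number such that every rank one subsheaf of $\Omega_{Y}^{\otimes i}\otimes T_{Y}^{\otimes j}$ has degree at most $(i+j)\eta$. Then, on a subsequence, one of the following holds.
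\begin{itemize}
\item[(a)] There is $\epsilon\gtrsim\gamma$ such that $H^{0}(m\cL)$ generates jets of order $\lfloor\epsilon m\rfloor$ at a general point. In particular, $\gamma^{d}\lesssim\vol(\cL)$.
\item[(b)] We have $\vol(\cL)=o(\gamma^{d})$. On a smooth projective model of $Y$ there are a big semi-ample $\Q$-divisor $A$ with $H^{0}(mA)\subset H^{0}(m\cL)$, and a fibration whose very general fiber $F$ has codimension $p$ with $0<p<d$, such that
\begin{itemize}
\item[$\bullet$] some non-zero section of $mA$ has order $\gtrsim m\gamma$ along $F$,
\item[$\bullet$] $\gamma^{p}\vol(A|_{F})\lesssim\vol(A)$, and
\item[$\bullet$] the foliation $\cF\subset T_{Y}$ of the fibration satisfies $-\deg\cF\lesssim\eta+\gamma^{-1}\deg\cL$.
\end{itemize}
\end{itemize}
\end{lem}

\begin{proof}
Let $qA$ be the free part of $|q\cL|$ on a resolution. For $q$ large and divisible we have $\gamma(A)\geq\gamma/2$. We also have $\vol(A)\geq\vol(\cL)/2$, since the Okounkov body of $\cL$ is exhausted by the contributions of single degrees \cite{lm}. As $Y$ is normal, $H^{0}(mA)\subset H^{0}(m\cL)$. Put $\epsilon_{i}=\epsilon_{i}(A)$. We may assume that every $\epsilon_{i}/\gamma$ converges. Let $p$ be the largest index for which the limit is positive. If $p=d$, then (a) holds with $\epsilon=\epsilon_{d}/2$. Suppose that $p<d$. Then $\vol(\cL)=o(\gamma^{d})$ by (F1).

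\begin{stepa}
We construct the fibration.

We work on the ample model of $A$. Fix a countable algebraically closed field of definition $k$ and a point $x$ generic over $k$. Put $t_{0}=2\epsilon_{p+1}$ and $t_{1}=\epsilon_{p}/2$. We may assume $t_{1}>2t_{0}$. Both $B_{x}(t_{0})$ and $B_{x}(t_{1})$ have codimension $p$ at $x$, so they share a component $F\ni x$ of codimension $p$. By (F1), the sections that define $B_{x}(t_{1})$ have order $>m(t_{1}-t_{0})>mt_{0}$ along $F$.

Let $y\in F$ be generic over $\overline{k(x)}$. Then $y$ is generic over $k$, and $B_{y}(t_{0})\subset B_{x}(t_{1})$. Near $y$ the second set equals $F$, and the first has codimension $p$. So $F$ is the only component of $B_{y}(t_{0})$ through $y$, and its Chow point is defined over $k(y)$. This gives a rational map to the Chow variety with very general fiber $F$.

Now $F$ is a component of the intersection of $p$ general sections among those that define $B_{x}(t_{1})$. The refined B\'ezout inequality \cite[Chapter 12]{fulton} gives
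$$(t_{1}-t_{0})^{p}\vol(A|_{F})\leq\vol(A).$$
This proves the first two items of (b). By restricting sections we get $\epsilon_{j}(A|_{F})\geq\epsilon_{p+j}$. Hence, by (F1),
$$\gamma(A|_{F})\prod_{i>p+1}\epsilon_{i}\leq\vol(A|_{F})\lesssim\gamma^{-p}\vol(A)\lesssim\prod_{i>p}\epsilon_{i}.$$
Thus $\gamma_{F}:=\gamma(A|_{F})=o(\gamma)$.
\end{stepa}

\begin{stepa}
We estimate $\deg\cF$.

Pass to a smooth model on which the fibration is a morphism, so that $F$ has trivial normal bundle. Removing a subset of codimension two from $Y$, we may assume that $\cF$ is a subbundle of $T_{Y}$. Let $\cC\subset\Omega_{Y}$ be its conormal bundle. Put $V=H^{0}(mA)$ and $N=\dim V$.

Filter Taylor expansions at the points of $Y$ lexicographically, first by the order $j$ along the leaf and then by the order $i$ inside the leaf. This induces a filtration of $V\otimes\cO_{Y}$ whose graded pieces embed in $\Sym^{j}\cC\otimes\Sym^{i}\cF^{\vee}\otimes\cO(m\cL)$. Let $\cJ_{i}\subset\Sym^{i}\cF^{\vee}$ be the saturated subsheaf given at the generic point by the initial forms of the elements of $H^{0}(F,mA)$. Then $\cJ=\bigoplus_{i\leq\gamma_{F}m}\cJ_{i}$ has rank $h^{0}(F,mA)$. The leading term of a section along $F$ has its coefficients in $H^{0}(F,mA)$. Therefore the associated graded sheaf of $V\otimes\cO_{Y}$ embeds in $\mathcal{S}\otimes\cO(m\cL)$, where
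$$\mathcal{S}=\bigoplus_{j\leq\gamma m}\Sym^{j}\cC\otimes\cJ.$$
Taking determinants, we get a non-zero section of $\bigwedge^{N}\mathcal{S}\otimes\cO(mN\cL)$.

Regard a fiber of $\mathcal{S}$ as a representation of $\mathrm{GL}_{p}$, acting through $\cC$. By Step 1, $N\gtrsim(\gamma m)^{p}h^{0}(F,mA)$. So there is a constant $\kappa>0$ such that, for each of the $p$ variables, at most $N/2$ elements of the monomial basis have exponent less than $\kappa\gamma m$ in that variable. Hence every weight of $\bigwedge^{N}\mathcal{S}$ has all coordinates at least $w=\lfloor\kappa\gamma mN/2\rfloor$. In other words, this representation is $\det^{w}$ times a polynomial representation.

Since $\cF^{\vee}=\bigwedge^{d-p-1}\cF\otimes(\det\cF)^{-1}$, a non-zero component of our section gives an embedding
$$\cO(-mN\cL)\otimes(\det\cC)^{-w}\otimes(\det\cF)^{w'}\subset\Omega_{Y}^{\otimes i}\otimes T_{Y}^{\otimes j},$$
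where $w'\leq\gamma_{F}mN=o(w)$ and $i+j\lesssim\gamma mN$. Moreover $\deg\cC=\deg\cF+\deg K_{Y}\leq\deg\cF+d\eta$. Therefore
$$-(w-w')\deg\cF\leq mN\deg\cL+(i+j+dw)\eta,$$
which is the last item of (b).\qedhere
\end{stepa}
\end{proof}

Let $E$ be a smooth quasi-projective variety with a line bundle $\xi$ and a $\Q$-line bundle $\cL$. We write $Y(E,\xi)$ for the $\Gm$-torsor of $\xi\boxtimes\xi^{-1}$ over $E\times E$, and $\cL_{2}$ for the pullback of $\cL\boxtimes\cL$ to it. The weight decomposition reads
\begin{equation}\label{eq--weights}
H^{0}(m\cL_{2})=\bigoplus_{j\in\mathbb{Z}}H^{0}(E,m\cL+j\xi)\otimes H^{0}(E,m\cL-j\xi).
\end{equation}

\begin{lem}\label{lem--diagonal}
Consider a sequence of such data, with $\dim E=e$, for which Lemma \ref{lem--gap} applies to $Y=Y(E,\xi)$ and $\cL_{2}$. Suppose that there are numbers $\sigma>0$ such that
\begin{itemize}
\item[(i)] $\gamma(B)\lesssim m\sigma$ whenever $B$ and $B'$ are effective divisors with $B+B'\sim 2m\cL+2\kappa K_{E}$ and $\kappa\geq 0$,
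\item[(ii)] $h^{0}\bigl(E,\Sym^{k}(\cO_{E}\oplus\Omega_{E})\otimes\cO(2m\cL)\bigr)\lesssim(k+1)^{e}(\sigma m)^{e}$ for $k=O_{m}(m)$, and
\item[(iii)] $\sigma^{2e+1}=o(\vol(\cL_{2}))$.
\end{itemize}
Then case {\rm(b)} occurs, and $\cF$ does not contain the tangent lines of the $\Gm$-orbits.
\end{lem}

\begin{proof}
By (iii) we have $\sigma=o(\gamma)$, where $\gamma=\gamma(\cL_{2})$.

Suppose that (a) holds. Put $J=\lfloor\epsilon m\rfloor$ and $N=\binom{J+2e+1}{2e+1}$. Choose $N$ weight vectors in \eqref{eq--weights} that generate the $J$-jets at a general point, and let $U$ be their span. Their Wronskian, that is, the determinant of their $J$-jets, is a non-zero section $s$ of $mN\cL_{2}+\kappa K_{Y}$ for some $\kappa\geq 0$. It is a weight vector, and up to a scalar it depends only on $U$.

The torsor is trivial over the diagonal, so it contains a copy $E'$ of $E$ lying over the diagonal. The conormal bundle of $E'$ is an extension of $\cO_{E}$ by $\Omega_{E}$. By (ii), vanishing to order $4J$ along $E'$ imposes
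$$\lesssim(\epsilon m)^{e+1}(\sigma m)^{e}=o(N)$$
conditions on $H^{0}(m\cL_{2})$. So $U$ has a basis at least half of whose members have order $\geq 4J$ along $E'$. Computing the Wronskian in this basis, we see that $s$ has order at least $2JN-JN=JN$ along $E'$.

Being a weight vector, $s$ comes from a section of a line bundle $B\boxtimes B'$ on $E\times E$ with $B+B'\sim 2mN\cL+2\kappa K_{E}$. This section has order at least $JN$ along the diagonal. Restricting it to $E\times\{y\}$ for very general $y$ gives $\gamma(B)\geq JN$. Then (i) gives $\epsilon\lesssim\sigma$, a contradiction.

So (b) holds. If $\cF$ contains the orbits, then a section of $m\cL_{2}$ has order $\gtrsim m\gamma$ along a very general orbit. The same is then true of its weight components. Hence a non-zero element of a summand of \eqref{eq--weights} has order $\gtrsim m\gamma$ at a very general point of $E\times E$. By (i), applied to both factors, this order is $\lesssim m\sigma$. This is again a contradiction.
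\end{proof}

\begin{lem}\label{lem--X}
For any sequence of primitive Calabi--Yau $n$-folds $(X,L)$, case {\rm(a)} of Lemma \ref{lem--gap} holds. Thus $\gamma(L)\lesssim 1$, and $H^{0}(mL)$ generates jets of order $\gtrsim m$ at a general point.
\end{lem}

\begin{proof}
The lemma applies with $\eta=0$, by (F2). In case (b) we have $\gamma(L)\to\infty$, so $-\deg\cF\leq o(1)$. The line bundle $(\det\cF)^{-1}$ is pseudo-effective by (F2). It is therefore trivial, by Lemma \ref{lem--primitive} (1). This contradicts the stability of $T_{X}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--line}]
If the theorem fails, then after rescaling $L$ we have a sequence with $1\leq L^{n}\leq 2$ and $L\pm 4\ell M$ pseudo-effective, where $\ell\to\infty$. Note that $M$ is not numerically trivial, since $X$ is simply connected. We take $E=X$, $\xi=M$, $\cL=L$ and $\sigma=1$.

The weights in \eqref{eq--weights} are $O_{m}(m)$, so $\cL_{2}$ is of finite type. For $|j|\leq\ell m$ the divisor $\frac{m}{2}L+jM$ has a non-zero section, so $\vol(\cL_{2})\gtrsim\ell$. This is condition (iii) of Lemma \ref{lem--diagonal}. Condition (i) follows from Lemma \ref{lem--X}, and (ii) follows from (F5).

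Every line bundle on $Y=Y(X,M)$ is the pullback of some $D_{1}\boxtimes D_{2}$, and we give it the degree $\deg D_{1}+\deg D_{2}$. Suppose that its dual embeds in the pullback of a tensor bundle of $X\times X$. For each weight $j$ that occurs in the embedding, $D_{1}+jM$ and $D_{2}-jM$ are pseudo-effective by (F2). As $T_{Y}$ is an extension of the pullback of $T_{X\times X}$ by $\cO_{Y}$, we can take $\eta=0$. If moreover $\deg D_{1}+\deg D_{2}<a$, then these two divisors are trivial. In that case only one weight occurs, and the embedding is given by a parallel tensor.

By Lemma \ref{lem--diagonal} we get a foliation $\cF\neq 0$ with $\deg\cF\to 0$ that injects into the pullback of $T_{X\times X}$. By the previous paragraph, its image agrees in codimension one with a parallel subbundle. This subbundle contains the tangent bundle of one factor, say the first. Restricting over $X\times\{y\}$, we obtain a splitting of the Atiyah sequence of $M$ pulled back to the torsor of $M$. Its component of weight zero is a holomorphic connection on $M$. Hence $M$ is numerically trivial, a contradiction.
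\end{proof}

\section{Proof of the main result}

For $n=2$, Theorem \ref{thm--main} follows from (F3), because $\Delta(\cE)$ is an integer. In this section we assume $n\geq 3$ and consider a sequence $(X,L,\cE)$ with
$$\delta:=\Delta(\cE)\cdot L^{n-2}\longrightarrow 0.$$

Let $X^{0}$ be the locus where $\cE$ is locally free. Its complement has codimension at least three. Let $\widetilde{G}$ and $\cP$ be the holonomy group and the principal bundle of $\mathcal{E}nd(\cE)\oplus T_{X}$. By (F2) and the Bochner principle, the image $\mathrm{Hol}$ of $\widetilde{G}$ in $\mathrm{GL}(T_{X,x})$ is $\mathrm{SL}_{n}$ or $\mathrm{Sp}_{n}$. The image of $\widetilde{G}$ in $\mathrm{PGL}(\cE_{x})$ is non-trivial and semisimple, since $\cE$ has no non-zero trace-free endomorphism. Let $\mathfrak{g}$ be a simple ideal of its Lie algebra, and let $G$ be the adjoint group of $\mathfrak{g}$. Then $G$ is a quotient of $\widetilde{G}$, and we may assume that it is constant along the sequence.

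The sheaf $\cA=\cP(\mathfrak{g})$ is a stable, self-dual direct summand of $\mathcal{E}nd(\cE)$ with trivial determinant. Bogomolov's inequality for the complementary summand gives
$$c_{2}(\cA)\cdot L^{n-2}\leq\delta.$$

Choose a flag $X=X_{n}\supset X_{n-1}\supset\dots\supset X_{2}=S$, cut out by very general members of $|qL|$. Here $q$ is so large and divisible that $qL$ is very ample and $\cA|_{S}$ is semistable (Mehta--Ramanathan). We have $S\subset X^{0}$. For a sheaf $\cU$ that is locally free along $S$, let $\tau(\cU)$ be the infimum of the $t$ for which the $\Q$-twisted bundle $\cU|_{S}\langle tL\rangle$ is nef. The next four lemmas produce many sections of the sheaves associated to $\cA$.

\begin{lem}\label{lem--negative}
For each $s\geq 2$ there are $\theta,C_{0}>0$, depending only on $n$ and $s$, with the following property. Let $\cU$ be $\Omega_{X}$ or $\cA$, of rank $s$, and assume $\tau(T_{X})\leq n\tau(\cU)$. Suppose that $0<m/i\leq\tau(\cU)/4$, and that the global sections of $\Sym^{i}\cU(mL)$ generate a subsheaf of rank at least $(1-\theta)R$, where $R$ is the rank of $\Sym^{i}\cU$.

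Then there is a prime divisor $D$ with $\deg D\leq C_{0}m/i$ such that the pullback of $\cU$ to the normalization of $\Gamma=D\cap S$ has a quotient bundle of slope at most $-\frac{1}{2}\tau(\cU)L\cdot\Gamma$.
\end{lem}

\begin{proof}
Put $\tau=\tau(\cU)$. Let $\mathbb{P}$ be the projective bundle of quotients of $\cU$ over $X^{0}$, with tautological class $\zeta$. There is an irreducible curve $B\subset\mathbb{P}$ over $S$ with
$$-\tau L\cdot B\leq\zeta\cdot B<-\tfrac{\tau}{2}L\cdot B.$$
On the normalization of $B$, the maximal slope of $\Omega_{X}$ is at most $n\tau L\cdot B$. Since $\det\cU$ is trivial, that of $\Omega_{\mathbb{P}/X}\subset\cU(-\zeta)$ is at most $s\tau L\cdot B$. A section of $i\zeta+mL$ of order $w$ along $B$ gives a non-zero map $\cO(-i\zeta-mL)\to\Sym^{w}\Omega_{\mathbb{P}}$ on this curve. Hence $i\tau/2-m\leq w(n+s)\tau$, and so $w\geq\beta i$ with $\beta=\frac{1}{4(n+s)}$.

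Let $\Sigma\subset X^{0}$ be the closed set of those $x$ over which some point of $\mathbb{P}$ is a zero of order $\geq\beta i$ of all sections. It contains the image of $B$. Near $x\in\Sigma$, in a suitable frame, every section has the form $\sum c_{\alpha}y^{\alpha}$, where the $y_{j}$ are $s-1$ fiber coordinates and $\mathrm{ord}_{x}c_{\alpha}\geq\beta i-|\alpha|$. Put $\theta=\frac{1}{2}(\beta/4)^{s-1}$. At least $2\theta R$ of the indices satisfy $|\alpha|\leq\beta i/2$.

Take $R'\geq(1-\theta)R$ generically independent sections. Every maximal minor of their coefficient matrix uses at least $\theta R$ of these indices. So their wedge product has order at least $\beta\theta iR/2$ at every point of $\Sigma$. In particular $\Sigma\neq X^{0}$. Since $S$ is very general, the image of $B$ is $D\cap S$, where $D$ is the closure of a divisorial component of $\Sigma$. The semistability of $\bigwedge^{R'}\Sym^{i}\cU$ gives $\frac{1}{2}\beta\theta iR\deg D\leq R'mL^{n}$, which bounds $\deg D$. The required quotient is the last Harder--Narasimhan quotient.
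\end{proof}

\begin{lem}\label{lem--tangent}
We have $\tau(T_{X})\lesssim 1$.
\end{lem}

\begin{proof}
Since $T_{X}=\bigwedge^{n-1}\Omega_{X}$, we have $\tau(T_{X})\leq(n-1)\tau(\Omega_{X})$. It is enough to bound $\tau(\Omega_{X})$.

By Lemma \ref{lem--X}, $V=H^{0}(mL)$ generically generates $J$-jets for some $J\gtrsim m$. Put $N=\binom{J+n}{n}$ and $W=H^{0}(tmL)$, where $t$ is a constant to be chosen. The kernel $\cK\subset V\otimes\cO_{X}$ of the jet map has rank $\dim V-N$. The elements of $V\otimes W$ of order $>J$ along the diagonal of $X\times X$ are sections of $\cK(tmL)$, so they span at most $(\dim V-N)\dim W$ dimensions. Filtering by the order along the diagonal, we get
$$\sum_{i\leq J}h^{0}\bigl(\Sym^{i}\Omega_{X}((1+t)mL)\bigr)\geq N\dim W.$$
Let $\rho_{i}$ be the rank of the subsheaf generated by the sections in the $i$-th term. By (F5),
$$\sum_{i\leq J}\rho_{i}\geq\Bigl(\frac{t}{1+t}\Bigr)^{n}(1-o_{m}(1))N.$$
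The ranks of the $\Sym^{i}\Omega_{X}$ with $i\leq J$ add up to $N$, and those with $i\geq J/2$ contribute at least half. So if $t$ is large in terms of $\theta$, then for some $i\in[J/2,J]$ the fraction of the rank that is generated is at least $1-\theta$. Here $(1+t)m/i\lesssim 1$. By Lemma \ref{lem--negative}, either $\tau(\Omega_{X})\lesssim 1$, or there is a prime divisor $D$ with $\deg D\lesssim 1$.

In the second case $D$ is big and $\vol(D)\lesssim 1$. Let $(X',D')$ be its ample model. It belongs to a bounded family by \cite[Corollary 1.6]{birkar-pol}, so the Cartier index of $D'$ is bounded \cite[Lemmas 2.24 and 2.25]{birkar-compl}. By \cite{kollar} and \cite[Lemma 7.1]{fujino}, $bD'$ is very ample for some $b\lesssim 1$. By Lemma \ref{lem--primitive} (2), $\Omega_{X}(2bD)$ is then generated outside codimension two. By the same lemma, for some $t'\lesssim 1$ the stable base locus of $t'L-2bD$ has codimension at least two. Both restrict to nef bundles on $S$. Thus $\tau(\Omega_{X})\leq t'$.
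\end{proof}

\begin{lem}\label{lem--sections}
Fix a representation $W$ of $G$. Let $\cW$ be the sheaf associated to a subrepresentation of $\Sym^{j}W$, let $R$ be its rank, and assume $j=O_{m}(m)$. Then
$$h^{0}(\cW(mL))\geq R\Bigl(\frac{L^{n}}{n!}m^{n}-C\delta j^{2}\bigl(m+\tau(\cA)j\bigr)^{n-2}-o_{m}(m^{n})\Bigr),$$
where $C$ depends only on $n$ and $W$.
\end{lem}

\begin{proof}
Put $\tau=\tau(\cA)$. For $k\in q\mathbb{Z}$ let $\varphi_{d}(k)=h^{0}(X_{d},\cW(kL))-h^{1}(X_{d},\cW(kL))$. The restrictions $\cW|_{X_{d}}$ are reflexive, so $\varphi_{d}(k)=0$ for $k\ll 0$. The restriction sequence gives $\varphi_{d}(k)-\varphi_{d}(k-q)\geq\varphi_{d-1}(k)$. Hence
\begin{equation}\label{eq--sum}
h^{0}(\cW(mL))\geq\sum_{k\leq m}\binom{(m-k)/q+n-3}{n-3}\varphi_{2}(k).
\end{equation}

Every irreducible representation of $G$ is a summand of a tensor power of $\mathfrak{g}$. Thus $\cW|_{S}$ is semistable, and $\tau(\cP(W)^{\vee})\leq C\tau$. By Serre duality and the Griffiths vanishing theorem for $\Sym^{j}\cP(W)^{\vee}$, we have $h^{1}(S,\cW(kL))=0$ for $k<-C\tau j-O_{m}(1)$. So $\varphi_{2}(k)\geq 0$ in this range.

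For the remaining $k\leq m$ we use $\varphi_{2}=\chi-h^{2}$. Since $G$ is simple, $c_{1}(\cW)=0$ and $\mathrm{ch}_{2}(\cW|_{S})=-\kappa\,c_{2}(\cA|_{S})$. Here $\kappa$ is a fixed multiple of the sum of the squared lengths of the weights, so $0\leq\kappa\leq Cj^{2}R$. Riemann--Roch, together with (F5) for $h^{2}=h^{0}(\cW^{\vee}(K_{S}-kL))$, gives
$$\varphi_{2}(k)\geq q^{n-2}R\Bigl(\frac{L^{n}}{2}\max\{k,0\}^{2}-C\delta j^{2}-o_{m}(m^{2})\Bigr).$$
Inserting this in \eqref{eq--sum} proves the lemma.
\end{proof}

\begin{lem}\label{lem--A}
We have $\tau(\cA)\lesssim 1$.
\end{lem}

\begin{proof}
Suppose that $\tau=\tau(\cA)\to\infty$. Let $s$ be the rank of $\cA$, and fix $\lambda\geq 4+2sC_{0}$. Choose a rational ratio $m/i$ between $\tau/(2\lambda)$ and $\tau/\lambda$. In Lemma \ref{lem--sections} for $\Sym^{i}\cA(mL)$, the ratio of the second term to the first is $\lesssim\delta/\tau^{2}$. By (F5), the fraction of the rank generated by global sections therefore tends to one. By Lemma \ref{lem--tangent} we may apply Lemma \ref{lem--negative}. We obtain a prime divisor $D$ with $a\leq\deg D\leq C_{0}\tau/\lambda$. We also obtain a quotient $Q$ of $\nu^{*}\cA$, of rank $\rho\geq 1$ and slope at most $-\frac{\tau}{2}L\cdot\Gamma$, where $\nu$ is the normalization of $\Gamma=D\cap S$.

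Let $p_{a}$ and $g$ be the arithmetic and geometric genus of $\Gamma$. The Jacobian ideal of $D$ lies in the conductor of $D$, which maps into the conductor of $\Gamma$ because $S$ is general. So the map $\nu^{*}\cO(-D)\to\nu^{*}\Omega_{X}$ vanishes on a divisor of degree at least $2(p_{a}-g)$. Hence
$$2(p_{a}-g)-\Gamma^{2}\leq\tau(T_{X})L\cdot\Gamma.$$

As in the proof of Bogomolov's restriction theorem, let $\cK$ be the kernel of $\cA|_{S}\to\nu_{*}Q$. Since $\mathrm{ch}_{2}(\nu_{*}Q)=\deg Q+\rho(p_{a}-g)-\rho\Gamma^{2}/2$, we get
$$\mathrm{ch}_{2}(\cK)\geq-c_{2}(\cA|_{S})+\tfrac{1}{2}\bigl(\tau-\tau(T_{X})\bigr)L\cdot\Gamma.$$
On the other hand, $\cA|_{S}(-\Gamma)\subset\cK\subset\cA|_{S}$, so the Harder--Narasimhan slopes of $\cK$ lie between $-L\cdot\Gamma$ and $0$. Bogomolov's inequality for the factors and the Hodge index theorem give
$$\mathrm{ch}_{2}(\cK)\leq\frac{s\,(L\cdot\Gamma)^{2}}{2\,(L|_{S})^{2}}.$$
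We have $L\cdot\Gamma=q^{n-2}\deg D$, $(L|_{S})^{2}\geq q^{n-2}$, and $c_{2}(\cA|_{S})\leq q^{n-2}\delta$. Therefore
$$\tau\leq\tau(T_{X})+\frac{2\delta}{a}+s\deg D\leq\tau(T_{X})+\frac{2\delta}{a}+\frac{\tau}{2}.$$
This contradicts $\tau\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--main}]
Choose rational numbers $t\to 0$ with $\delta/t^{n}\to 0$, and integers $\ell\to\infty$ with $t\ell\to 0$. Then $\delta\ell^{n}\to 0$.

\begin{stepb}\label{step--E}
We define the flag bundle.

Both $G$ and the adjoint group of $\mathrm{Hol}$ are simple quotients of the connected reductive group $\widetilde{G}$. So we may assume that one of the following holds.
\begin{itemize}
\item[(I)] The kernel of $\widetilde{G}\to G$ maps onto $\mathrm{Hol}$. Let $P\subset G$ be any fixed maximal parabolic subgroup.
\item[(II)] The two quotients coincide. Let $P\subset G$ be the stabilizer of a line in $T_{X,x}$, which is a maximal parabolic subgroup.
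\end{itemize}
Put $Z=G/P$, $f=\dim Z\geq 1$, and $e=n+f$. Let $\pi\colon E\to X^{0}$ be the associated bundle with fiber $Z$. In case (II) it is the bundle of lines in $T_{X}$. Put
$$\xi=-K_{E}=-K_{E/X^{0}},\qquad\cL=\ell\xi+\pi^{*}L,\qquad Y=Y(E,\xi).$$
The fiber of $Y\to X^{0}\times X^{0}$ is homogeneous under $\widetilde{G}\times\widetilde{G}$. We call a vector bundle on $E$ or $Y$ {\em homogeneous} if it is associated to a representation of the stabilizer of a point of the fiber. By (F4), every global section of a homogeneous bundle comes from an invariant section on the fiber.

The sheaf $\pi_{*}\cO(j\xi)$ is associated to a subrepresentation of $\Sym^{j}H^{0}(Z,-K_{Z})$, and its rank is comparable to $j^{f}$. A generically bijective map from $\pi_{*}\cO(\xi)$ to a sum of copies of an ample line bundle shows that $\cL$ and $\cL_{2}$ are of finite type. By (F5) and Lemmas \ref{lem--sections} and \ref{lem--A}, $h^{0}(E,j\xi+m\pi^{*}L)$ is comparable to $j^{f}m^{n}$ for $\ell m/2\leq j\leq 2\ell m$. Therefore
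\begin{equation}\label{eq--volumes}
\ell^{f}\lesssim\vol(\cL)\lesssim\ell^{f},\qquad\vol(\cL_{2})\gtrsim\ell^{2f+1}.
\end{equation}
\end{stepb}

\begin{stepb}\label{step--split}
We show that no non-zero homogeneous subbundle $U\subset\pi^{*}T_{X}$ lifts to $T_{E}$.

In case (I) we have $U=\pi^{*}T_{X}$. Given a lift, the Lie derivative along lifted vector fields is a holomorphic connection on $\pi_{*}T_{E/X^{0}}$. It induces a connection on the direct summand $\cA$, contrary to (F3).

In case (II), $U$ contains the tautological line bundle. Locally on $X^{0}$, a lift of this line bundle is the geodesic spray of a torsion-free connection. The Christoffel symbols of this connection are determined up to terms $\phi_{i}\delta^{k}_{j}+\phi_{j}\delta^{k}_{i}$, where $\delta^{k}_{j}$ is the Kronecker symbol. Exactly one choice makes the holomorphic volume form parallel. So $T_{X}$ has a holomorphic connection on $X^{0}$, again contrary to (F3).
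\end{stepb}

\begin{stepb}\label{step--degree}
We define degrees on $E$ and $Y$, and we describe the foliations of small degree.

We have $\Pic(E)_{\Q}=\Q\xi\oplus\Pic(X)_{\Q}$. Put $\deg(j\xi+\pi^{*}D)=j/\ell+\deg D$. Every line bundle on $Y$ is the pullback of some $B_{1}\boxtimes B_{2}$, and we give it the degree $\deg B_{1}+\deg B_{2}$. Then $\deg\cL$ and $\deg\cL_{2}$ are bounded. We give the argument for $Y$; the one for $E$ is the same with one factor.

Let $\Lambda^{-1}$ be a rank one subsheaf of a tensor product of $k$ bundles, each of which is $\Omega_{Y}$, $T_{Y}$, or the pullback of $T_{X\times X}$. A fixed power of $\Lambda$ is the pullback of $(j_{1}\xi+\pi^{*}D_{1})\boxtimes(j_{2}\xi+\pi^{*}D_{2})$, with integers $j_{i}$ and line bundles $D_{i}$. Take a non-zero weight component of the corresponding section, which fixes $j_{1}$ and $j_{2}$. Pass to a graded piece, and restrict to $E\times\{y\}$ for a general $y$. We obtain a non-zero section of $j_{1}\xi+\pi^{*}D_{1}$ twisted by a tensor product of $\lesssim k$ copies of $\pi^{*}T_{X}$, $T_{E/X^{0}}$ and their duals. Restriction to a fiber shows that $-j_{1}\lesssim k$. Pushing forward, we get a non-zero section of
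\begin{equation}\label{eq--section}
\cO(D_{1})\otimes\Omega_{X}^{\otimes i}\otimes T_{X}^{\otimes i'}\otimes\cA^{\otimes b},\qquad b\lesssim|j_{1}|+k.
\end{equation}
Here we used that an irreducible representation of $G$ with highest weight $\lambda$ occurs in $\mathfrak{g}^{\otimes b}$ for some $b\lesssim|\lambda|$. By semistability $\deg D_{1}\geq 0$. The same holds for the second factor. Hence Lemma \ref{lem--gap} applies with $\eta\lesssim 1/\ell$.

By \eqref{eq--volumes} the widths tend to infinity. So in case (b) the foliation satisfies $-\deg\cF\leq o(1)$. Let $\cF_{v}$ be the intersection of $\cF$ with the vertical tangent bundle, and let $\cF_{h}$ be the image of $\cF$ in the pullback of the tangent bundle of the base. We claim that {\em $\cF_{v}$ and $\cF_{h}$ agree in codimension one with homogeneous subbundles}.

Each of the two has degree at most $o(1)$, so both degrees tend to zero. Apply the discussion above to the determinant of either one. It gives $\deg D_{i}\to 0$ and $|j_{i}|\lesssim\ell$.

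Let $\alpha$ be a non-zero movable curve class on $X$, and let $\mu$ be the maximal slope of $\cA$ with respect to $\alpha$. The minimal slope is $-\mu$. The monomials with at least $3i/4$ factors from the last Harder--Narasimhan quotient of $\cA$ make up a fraction $\gtrsim 1$ of all monomials of degree $i$. So a fraction $\gtrsim 1$ of the rank of $\Sym^{i}\cA$ lies in a quotient with maximal slope at most $-i\mu/2$. By Lemmas \ref{lem--sections} and \ref{lem--A} and by (F5), the sections of $\Sym^{i}\cA(tiL)$ generate a fraction $1-o(1)$ of the rank. Some section thus survives in this quotient, and therefore $\mu\leq 2tL\cdot\alpha$.

Now \eqref{eq--section}, (F2) and (F4) give $D_{i}\cdot\alpha\geq-t'L\cdot\alpha$ for all movable $\alpha$, where $t'\lesssim t\ell\to 0$. Hence $D_{i}+t'L$ is pseudo-effective \cite{bdpp}, and its degree tends to zero. By Lemma \ref{lem--primitive} (2), there are $t''\to 0$ such that $t''L\pm D_{i}$ are both pseudo-effective. By Theorem \ref{thm--line}, $D_{i}$ is trivial.

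Thus a power of the Pl\"ucker section of our subsheaf is a section of a homogeneous bundle. It is invariant, and so it vanishes nowhere. This proves the claim.
\end{stepb}

\begin{stepb}\label{step--width}
We prove that $\gamma(\cL)\lesssim\sigma:=\ell^{f/e}$.

By \eqref{eq--volumes}, it is enough to exclude case (b) of Lemma \ref{lem--gap} for $(E,\cL)$. In that case $\cF_{v}$ is integrable and homogeneous, so it corresponds to a Lie algebra between $\mathfrak{p}=\mathrm{Lie}(P)$ and $\mathfrak{g}$. As $P$ is maximal, $\cF_{v}$ is zero or $T_{E/X^{0}}$. If $\cF_{v}=0$, then $\cF$ is a lift of $\cF_{h}$ in codimension one, hence everywhere. This contradicts Step \ref{step--split}.

So $\cF$ contains $T_{E/X^{0}}$, and it is the pullback of a foliation on $X^{0}$. Then $\cF_{h}$ comes from a $\widetilde{G}$-invariant proper subspace of $T_{X,x}$, which is zero. Thus the fibration is $\pi$, and $p=n$.

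The space $H^{0}(mA)$ generates a subsheaf of $\pi_{*}\cO(m\cL)$ of rank at most $h^{0}(F,mA)$. By (F5), $\vol(A)\lesssim\vol(A|_{F})$. The second item of (b) then gives $\gamma(\cL)\lesssim 1$, contrary to \eqref{eq--volumes}.
\end{stepb}

\begin{stepb}
We apply Lemma \ref{lem--diagonal} and reach a contradiction.

We check its three conditions. In (i), the divisor $B+B'\sim 2(\ell m-\kappa)\xi+2m\pi^{*}L$ is effective, so $\kappa\leq\ell m$. By Step \ref{step--E}, a multiple of $4m\cL-B-B'\sim 2(\ell m+\kappa)\xi+2m\pi^{*}L$ is effective. Hence $\gamma(B)\leq 4m\gamma(\cL)\lesssim m\sigma$ by Step \ref{step--width}.

In (ii) we may replace $\Omega_{E}$ by $\pi^{*}\Omega_{X}\oplus\Omega_{E/X^{0}}$. On $Z$ this is a subbundle of a trivial bundle. So the direct image of the bundle in (ii) has rank $\lesssim(k+1)^{e}(\ell m)^{f}$. It is the twist by $2mL$ of a polystable sheaf of degree zero, and (F5) gives (ii).

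Condition (iii) follows from \eqref{eq--volumes}, since $f<e$ implies $f/e<(2f+1)/(2e+1)$.

We obtain a foliation $\cF\neq 0$ on $Y$, as in Step \ref{step--degree}, that does not contain the $\Gm$-orbits. Let $\chi$ be the character of $\mathfrak{p}$ given by $\xi$. The fiber of $Y$ has the isotropy algebra
$$\mathfrak{h}=\{(u,u')\in\mathfrak{p}\oplus\mathfrak{p}\mid\chi(u)=\chi(u')\}\subset\mathfrak{g}\oplus\mathfrak{g},$$
and the orbits correspond to $(\mathfrak{p}\oplus\mathfrak{p})/\mathfrak{h}$. So $\cF_{v}$ corresponds to a Lie algebra $\mathfrak{q}\supset\mathfrak{h}$ that does not contain $\mathfrak{p}\oplus\mathfrak{p}$. If a projection of $\mathfrak{q}$ were larger than $\mathfrak{p}$, it would be $\mathfrak{g}$. The intersection of $\mathfrak{q}$ with that factor would then be an ideal containing $\ker\chi\neq 0$, hence the whole factor, and we would get $\mathfrak{q}\supset\mathfrak{p}\oplus\mathfrak{p}$. Therefore $\mathfrak{q}=\mathfrak{h}$, that is, $\cF_{v}=0$.

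Consequently, a non-zero homogeneous subbundle $U$ of the pullback of $T_{X\times X}$ lifts to $T_{Y}$. In both (I) and (II), some element $g$ of the kernel of $\widetilde{G}\to G$ acts on $T_{X,x}$ by a scalar different from $1$. Since $(g,1)$ preserves $U$, we have $U=U_{1}\oplus U_{2}$, where $U_{i}$ is the pullback of a homogeneous subbundle of $\pi^{*}T_{X}$ from the $i$-th factor. Say $U_{1}\neq 0$. Compose the lift of $U_{1}$ with the first projection to $T_{E}$, restrict over $E\times\{y\}$, and take the component of weight zero. The result is a lift of $U_{1}$ to $T_{E}$, which contradicts Step \ref{step--split}.\qedhere
\end{stepb}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--bounded}]
By Theorem \ref{thm--main}, a stable sheaf with $\Delta\cdot L^{n-2}\leq w$ forces $L^{n}\leq(w/c)^{n/(n-2)}$. Since $K_{X}\sim 0$, the pairs $(X,L)$ are then bounded by the theorem of Koll\'ar--Matsusaka \cite{km}. The statements on $c_{2}(X)$ are the case $\cE=T_{X}$, which is stable by (F2) and has $\Delta(T_{X})=2nc_{2}(X)$.
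\end{proof}

\end{document}
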